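\documentclass{amsart}
\usepackage{amsmath,amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\C{\mathbb{C}}
\newcommand\N{\mathbb{N}}
\newcommand\cN{\mathcal{N}}
\newcommand\eps{\varepsilon}

\begin{document}

\title{An approximate Nullstellensatz for bounded operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p_1,\dots,p_k$ be noncommutative polynomials. We show that the equations $p_1=\dots=p_k=0$ can be solved to within $\eps$ in operator norm, by Hilbert space operators of norm at most $\eps^{-o(1)}$, if and only if they have a solution in some non-zero algebra. More generally, a polynomial $q$ lies in the two-sided ideal generated by the $p_j$ if and only if $\|q(X)\|$ is controlled by the $\|p_j(X)\|$ through a \L{}ojasiewicz inequality. For algebraic coefficients the exponent $o(1)$ is $O(1/\log\log\log\frac1\eps)$, and this is best possible. For relations of Lie type the norms can be taken to be $O(\log\frac1\eps)$, and for the canonical commutation relations $O(\log^{1/2}\frac1\eps)$. These bounds are also sharp. The single equation $[D,X]=1$ was studied by Brown--Pearcy, Popa and Tao.
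\end{abstract}

\maketitle

\section*{Introduction}

Let $H$ be an infinite dimensional complex Hilbert space, and let $B(H)$ be its algebra of bounded operators. The equation $[D,X]=1$ is solved by differentiation and multiplication by $x$ on $\C[x]$, but by the theorem of Wintner \cite{wintner} and Wielandt \cite{wielandt} it has no solution in $B(H)$. This obstruction is fragile. The work of Brown and Pearcy \cite{bp} provides $D,X\in B(H)$ with $([D,X]-1)^2=0$, and a similarity then makes $[D,X]-1$ as small as one likes. The cost of doing so is modest:

\begin{theorem}[Popa \cite{popa}, Tao \cite{tao}]\label{old}
Let $0<\eps\le\frac12$. Every pair $D,X\in B(H)$ with $\|[D,X]-1\|\le\eps$ satisfies $\|D\|\|X\|\ge\frac12\log\frac1\eps$, and some such pair satisfies $\|D\|\|X\|=O(\log^5\frac1\eps)$.
\end{theorem}

Here we show that every obstruction of Wintner--Wielandt type is fragile, and we determine how large the cost can be.

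Let $F=\C\langle x_1,\dots,x_d\rangle$ be the free unital algebra. A \emph{system} is a tuple $p=(p_1,\dots,p_k)$ in $F$, and $I$ will denote the two-sided ideal that it generates. We call $p$ \emph{consistent} if $1\notin I$. Equivalently, the equations $p_j=0$ can be solved by linear maps on some non-zero vector space, with no continuity required. For $X\in B(H)^d$ write $\|X\|\coloneqq\max_i\|X_i\|$ and $\|p(X)\|\coloneqq\max_j\|p_j(X)\|$, and put
$$ R_p(\eps)\coloneqq\inf\{\|X\| : X\in B(H)^d,\ \|p(X)\|\le\eps\}\in[0,\infty].$$
Throughout, the positive constants $C,c$, and the constants implied by $O(\cdot)$, may depend on the given polynomials but on no other parameter, unless this is indicated by a subscript.

There is an evident algebraic constraint on approximate solutions.

\begin{proposition}\label{easy}
If $q\in I$, then $\|q(X)\|\le C(1+\|X\|)^C\|p(X)\|$ for all $X\in B(H)^d$. In particular, if $p$ is inconsistent, then $R_p(\eps)\ge\eps^{-c}$ for all small $\eps$.
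\end{proposition}

\begin{proof}
Write $q$ as a finite sum of terms $fp_jg$ with $f,g\in F$, evaluate at $X$, and take norms. For the second claim take $q=1$.
\end{proof}

Our main result is the converse.

\begin{theorem}[Nullstellensatz]\label{main}
Let $p$ be a system, and let $q\in F\setminus I$. Then there exist $c>0$ and tuples $X_\eps\in B(H)^d$, $0<\eps\le\frac12$, such that
$$\|p(X_\eps)\|\le\eps,\qquad \|q(X_\eps)\|\ge c,\qquad \|X_\eps\|\le\eps^{-o(1)}\quad(\eps\to0).$$
\end{theorem}

Thus \emph{$p$ is consistent if and only if $R_p(\eps)\le\eps^{-o(1)}$}. Moreover, \emph{a polynomial $q$ belongs to $I$ if and only if there are $C,\theta>0$ with}
$$\|q(X)\|\le C(1+\|X\|)^C\|p(X)\|^\theta\qquad\text{for all }X\in B(H)^d.$$
No hypothesis is placed on the ideal, and no radical appears.

Earlier Nullstellens\"atze for $F$ are surveyed by Vol\v{c}i\v{c} \cite{volcic}. Bergman's theorem \cite{hm} treats left ideals. A two-sided ideal is determined by its matrix zeros if it is homogeneous \cite{sss}, or in certain cases where its relations can be solved by rational expressions \cite{kvv}. General two-sided ideals are not determined by their zeros, even in $B(H)$, as the example $[x_1,x_2]-1$ shows. As a way around this example, \cite[Section 6]{volcic} asks whether ideal membership is detected by inequalities between the ranks of matrix values; see \cite{yy} for recent work on that question. Theorem \ref{main} shows that it is detected by inequalities between the norms of operator values.

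Behind Theorem \ref{main} lies an exact statement, which extends the Brown--Pearcy example to all systems.

\begin{theorem}[Square-zero errors]\label{exact}
Let $p$ be consistent and let $n\ge1$. Then there exists $X\in B(H)^d$ such that $f(X)g(X)=0$ whenever $f,g\in I$ and $\deg f+\deg g\le n$.
\end{theorem}

By Makar-Limanov's Freiheitssatz \cite{ml}, a non-constant element of a free algebra over a field of characteristic zero generates a proper ideal. We therefore obtain an operator version of the fundamental theorem of algebra.

\begin{corollary}
Let $f\in F$ be non-constant. Then $f(X)^2=0$ for some $X\in B(H)^d$, and $R_f(\eps)\le\eps^{-o(1)}$.
\end{corollary}

Membership in $I$ is undecidable in general, so one might expect no common rate in Theorem \ref{main}. For algebraic coefficients there is one, and we can identify it.

\begin{theorem}[The universal bound]\label{universal}\leavevmode
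\begin{enumerate}
\item[(i)] If $p$ is consistent and has algebraic coefficients, then for all small $\eps$,
$$R_p(\eps)\le\eps^{-C/\log\log\log\frac1\eps}.$$
\item[(ii)] There is a consistent system with integer coefficients such that for all small $\eps$,
$$R_p(\eps)\ge\eps^{-c/\log\log\log\frac1\eps}.$$
\item[(iii)] For any positive function $\delta$ with $\delta(\eps)\to0$ as $\eps\to0$, there is a consistent system with complex coefficients such that $R_p(\eps)\ge\eps^{-\delta(\eps)}$ along a sequence $\eps\to0$.
\end{enumerate}
\end{theorem}

For Weyl algebras, and more generally for all quotients of enveloping algebras of finite dimensional Lie algebras, the same construction does much better.

\begin{theorem}[Logarithmic bounds]\label{lie}
Let $p$ be consistent, and suppose that each $[x_i,x_j]$ is congruent modulo $I$ to a polynomial $\ell_{ij}$ of degree at most one. Then $R_p(\eps)=O(\log\frac1\eps)$ for $0<\eps\le\frac12$. If all the $\ell_{ij}$ are constants, then $R_p(\eps)=O(\log^{1/2}\frac1\eps)$. Each bound is attained, up to a constant, by some system in its class.
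\end{theorem}

In the case $p=[x_1,x_2]-1$ this replaces the exponent $5$ in Theorem \ref{old} by $1$, as predicted in \cite{tao}.\footnote{We recall an unpublished note of B.~Bilich lowering the exponent to $4$, but have not been able to consult it.}

Let us describe the construction. The algebra $F/I$ acts on itself, and each $x_i$ maps the finite dimensional space $A_l$ of elements of degree at most $l$ into $A_{l+1}$. We would like to stop at degree $n$, and so must decide what to do with vectors of top degree. Take a space $K$ large enough to contain a copy of $E\coloneqq A_n\otimes K$. The map $Vu\coloneqq1\otimes u$ then stores any vector of $E$ in degree zero. Modulo the range of $V-z$, for a scalar $z\neq0$, every vector is equivalent to one of degree zero, to which the $x_i$ can be applied again. If $V$ commuted with the $x_i$, we would get an exact bounded solution on the quotient. It does not. However, the defect $x_i\otimes u-1\otimes x_iu$ has degree one, and it lies in the kernel of the multiplication map $W(a\otimes u)\coloneqq au$. On this kernel the relations hold exactly until degree $n$ is reached. An error therefore cannot be followed by a second one for about $n$ steps, and a change of norm makes the errors exponentially small in $n$.

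\begin{remark}
The last step comes from \cite{tao}, where almost upper triangular matrices with the error confined to a corner are conjugated by a diagonal matrix. There the matrices are found by solving a nonlinear system special to the commutator. The maps $V$ and $W$ are the first contracting homotopy and the augmentation of the bar resolution, and truncation by degree is also used in Bergman's theorem. Our passage from Banach to Hilbert space is a variant of Rota's renorming \cite{rota}. The proof of Theorem \ref{universal} uses a noncommutative form of the bounded degree closure from the polynomial calculus \cite{cei}, and repeated squaring in the spirit of Mayr and Meyer \cite{mm}.
\end{remark}

\section{Proof of the Nullstellensatz}

Let $F_l$ be the space of polynomials of degree at most $l$, and let $|w|$ be the length of a word $w$. Fix $n\ge1$. For the sake of Theorem \ref{universal} we work with something weaker than an ideal. A \emph{truncated ideal} is a subspace $J\subset F_{2n}$ such that $1\notin J$ and
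$$x_if,\ fx_i\in J\qquad\text{whenever }f\in J\cap F_{2n-1},\ 1\le i\le d.$$
The basic example is $I\cap F_{2n}$ for a consistent system. For $0\le l\le2n$ let $A_l$ be the image of $F_l$ in $F_{2n}/J$. Multiplication in $F$ induces products $A_l\times A_{l'}\to A_{l+l'}$ for $l+l'\le2n$, which are associative in total degree at most $2n$.

A \emph{normal basis} is a set $\cN$ of words of length at most $2n$ such that, for each $l\le 2n$, its words of length at most $l$ form a basis of $A_l$. Such sets exist, and they all contain the empty word $1$. Fix a normal basis and weights $\rho_1,\dots,\rho_d\ge1$. Let $\rho(w)$ be the product of the weights of the letters of $w$, and give $A_{2n}$ the norm
$$\Big\|\sum_{w\in\cN}c_ww\Big\|\coloneqq\sum_{w\in\cN}|c_w|\rho(w).$$
For $f\in F_{2n}$ we write $\|f\|$ for the norm of its image. Let $\kappa\ge1$ be such that
\begin{equation}\label{kappa}
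\|x_ia\|\le\kappa\rho_i\|a\|\qquad(a\in A_{2n-1},\ 1\le i\le d).
\end{equation}
Some such $\kappa$ exists, since the spaces are finite dimensional.

\begin{proposition}[Main construction]\label{core}
There exist a Banach space $M$, a unit vector $\xi\in M$, and operators $Y_1,\dots,Y_d$ on $M$ with $\|Y_i\|\le8\kappa^2\rho_i$, such that:
\begin{enumerate}
\item[(a)] $f(Y)g(Y)=0$ whenever $f,g\in J$ and $\deg f+\deg g\le n$;
\item[(b)] for $f\in F_n$, the vector $f(Y)\xi$ has norm at least $\|f\|$, and it vanishes if $f\in J$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the spaces.} Let $K$ be the weighted $\ell^1$ space whose basis consists of all finite strings $(w_1,\dots,w_r)$ of words of $\cN$ of length at most $n$, the norm of a string being $\rho(w_1)\cdots\rho(w_r)$. Let $\Omega$ be the empty string. Put $E_l\coloneqq A_l\otimes K$ and $E\coloneqq E_n$. We use two equivalent norms on $E_{2n}$: for $u=\sum_{w\in\cN}w\otimes u_w$, set
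$$\|u\|\coloneqq\sum_w\rho(w)\|u_w\|,\qquad\|u\|'\coloneqq\sum_w\kappa^{|w|}\rho(w)\|u_w\|.$$
On $E$ we have $\|u\|\le\|u\|'\le\kappa^n\|u\|$. Let $P_l$ be the projection onto $E_l$ which deletes the terms with $|w|>l$. It is contractive in both norms.

Polynomials act on the first tensor factor whenever the degrees permit. By \eqref{kappa}, and because $x_iw\in A_{|w|+1}$, we have
\begin{equation}\label{mult}
\|x_iu\|\le\kappa\rho_i\|u\|,\qquad\|x_iu\|'\le\kappa^2\rho_i\|u\|'\qquad(u\in E_{2n-1}).
\end{equation}

The formula $\iota(w\otimes(w_1,\dots,w_r))\coloneqq(w,w_1,\dots,w_r)$ defines an isometry $\iota\colon(E,\|\cdot\|)\to K$, and $K$ is the $\ell^1$ direct sum of $\C\Omega$ and $\iota(E)$. Define $V\colon E\to E_0$ and $W\colon E\to E_{2n}$ by
$$Vu\coloneqq1\otimes\iota u,\qquad W(a\otimes\iota u)\coloneqq au,\qquad W(a\otimes\Omega)\coloneqq0$$
for $a\in A_n$ and $u\in E$. Then $\|Vu\|'=\|u\|$, and the first inequality in \eqref{mult} gives $\|Wu\|\le\|u\|'$. Also
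\begin{equation}\label{vw}
WVu=u\quad(u\in E),\qquad W(x_iu)=x_iWu\quad(u\in E_{n-1}).
\end{equation}

\emph{Step 2: the operators.} Put $z\coloneqq\frac12\kappa^{-n}$ and $T\coloneqq V-z\colon E\to E$. We have
$$\|Tu\|'\le\tfrac32\|u\|,\qquad\|zP_nWu\|\le\tfrac12\|u\|,\qquad P_nWT=1-zP_nW.$$
Hence $L\coloneqq(1-zP_nW)^{-1}P_nW$ is a left inverse of $T$, and $\|Lu\|\le2\|u\|'$. It follows that $\Pi\coloneqq1-TL$ is an idempotent with kernel $TE$ and range
$$M\coloneqq\ker(P_nW),$$
and that $\|\Pi u\|'\le4\|u\|'$. We give $M$ the norm $\|\cdot\|'$.

Next define $\sigma\colon E\to E_{n-1}$ by
$$\sigma\coloneqq P_{n-1}+z^{-1}V(1-P_{n-1})=1+z^{-1}T(1-P_{n-1}).$$
This map is the identity on $E_{n-1}$, and $\Pi\sigma=\Pi$. Furthermore,
\begin{align*}
\|\sigma u\|'&\le\|P_{n-1}u\|'+2\kappa^n\|(1-P_{n-1})u\|\\
&=\|P_{n-1}u\|'+2\|(1-P_{n-1})u\|'\le2\|u\|'.
\end{align*}
We now set
$$Y_iu\coloneqq\Pi(x_i\sigma u)\qquad(u\in M).$$
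By \eqref{mult}, $\|Y_i\|\le8\kappa^2\rho_i$.

\emph{Step 3: the action on the kernel of $W$.} For $0\le l\le n$ put $M_l\coloneqq E_l\cap\ker W\subset M$. If $l<n$ and $u\in M_l$, then $\sigma u=u$, and $x_iu\in M_{l+1}$ by \eqref{vw}. Thus $Y_iu=x_iu$. By iteration,
\begin{equation}\label{good}
f(Y)u=fu\qquad(u\in M_l,\ f\in F_{n-l}).
\end{equation}
In particular, $\xi\coloneqq1\otimes\Omega\in M_0$ satisfies $f(Y)\xi=f\otimes\Omega$ for $f\in F_n$. This proves (b).

\emph{Step 4: the errors.} We claim that
\begin{equation}\label{defect}
Y_i\Pi u-\Pi(x_iu)\in M_1\qquad(u\in E_{n-1}).
\end{equation}
The vector $\sigma\Pi u-u$ lies in $E_{n-1}$ and is annihilated by $\Pi$, so it equals $Tv$ for some $v\in E$. Since $zv=Vv-Tv$, we have $v\in E_{n-1}$. We may therefore form
$$\Delta\coloneqq x_iTv-T(x_iv)=x_iVv-V(x_iv)\in E_1.$$
By \eqref{vw}, $W\Delta=x_iv-x_iv=0$, so $\Delta\in M_1$. Consequently
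$$Y_i\Pi u-\Pi(x_iu)=\Pi(x_iTv)=\Pi\Delta=\Delta,$$
which proves \eqref{defect}.

Since $Y_iM_l\subset M_{l+1}$ for $l<n$, induction on $|w|$ using \eqref{defect} gives
$$w(Y)\Pi u-\Pi(wu)\in M_{|w|}\qquad(u\in E_0,\ |w|\le n).$$
Moreover $\Pi E_0=M$, because $\Pi=z^{-1}\Pi V$. If $g\in J\cap F_l$ with $l\le n$, then $gu=0$ for all $u\in E_0$, and we conclude that $g(Y)M\subset M_l$. On the other hand, \eqref{good} shows that $f(Y)M_l=0$ for $f\in J\cap F_{n-l}$. This proves (a).
\end{proof}

We now move to Hilbert space, making the errors small at the same time.

\begin{corollary}\label{hilbert}
Suppose that $p_1,\dots,p_k\in J$ have degree at most $s$, where $2s<n$. Put $R\coloneqq8\kappa^2\max_i\rho_i$. For every $q\in F_n\setminus J$ and $0<t\le1$ there exists $X\in B(H)^d$ with
$$\|X\|\le CR/t,\qquad\|p(X)\|\le CR^st^{n-2s},\qquad\|q(X)\|\ge\|q\|/\sqrt2,$$
where $C\ge1$ depends only on $d$ and $p$. Moreover, $f(X)g(X)=0$ whenever $f,g\in J$ and $\deg f+\deg g\le n$.
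\end{corollary}

\begin{proof}
Take $M,\xi,Y$ from Proposition \ref{core}, and put $N\coloneqq n-2s$. We have $\|p_j(Y)\|\le C_0R^s$, where $C_0\ge1$ depends only on $p$. Let $y_1,\dots,y_r$, with $r=d+k$, be the polynomials
$$\frac{t\,x_i}{R}\quad(1\le i\le d),\qquad\frac{p_j}{C_0R^st^N}\quad(1\le j\le k).$$
For a finite sequence $\alpha$ in $\{1,\dots,r\}$, possibly empty, let $y_\alpha$ be the corresponding product. It is a scalar multiple of an expression $w_0p_{j_1}w_1\cdots p_{j_m}w_m$, where the $w_i$ are words. By (a) and (b), $y_\alpha(Y)\xi=0$ unless each of $w_1,\dots,w_m$ has length greater than $N$. In that case $y_\alpha(Y)\xi$ has norm at most $t^{|w_0|+\dots+|w_m|-mN}$. Thus its norm is always at most $1$.

Choose $\psi\in M^*$ of norm one with $|\psi(q(Y)\xi)|\ge\|q\|$, and for $f\in F$ put
$$|f|^2\coloneqq\sum_\alpha(2r)^{-|\alpha|}\,\big|\psi\big(y_\alpha(Y)f(Y)\xi\big)\big|^2.$$
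Every word is a multiple of some $y_\beta$, so the sum converges. It defines a Hilbertian seminorm on $F$ with
$$|1|\le\sqrt2,\qquad|q|\ge\|q\|>0,\qquad|y_if|\le\sqrt{2r}\,|f|.$$
Let $H_0$ be the Hausdorff completion, a non-zero separable Hilbert space. Left multiplication by $x_i$ induces a bounded operator $X_i$ on $H_0$, and the three required bounds hold with $C=C_0\sqrt{2r}$. If $h(Y)=0$, then $|hf|=0$ for all $f$, so $h(X)=0$. This gives the last assertion. Finally, replace $X_i$ by $X_i\otimes1$ on $H_0\otimes H\cong H$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{exact}]
In both theorems $I$ is proper. Choose a set of words such that, for every $l$, those of length at most $l$ form a basis of the image of $F_l$ in $F/I$. For each large $n$, apply Corollary \ref{hilbert} to $J=I\cap F_{2n}$, with the resulting normal basis and with $\rho_i=1$. Taking $q=1$ proves Theorem \ref{exact}.

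For general $q\notin I$, the number $c\coloneqq\|q\|/\sqrt2>0$ does not depend on $n$. Choosing $t$ so that $CR^st^{n-2s}=\eps$, we obtain $X$ with
$$\|p(X)\|\le\eps,\qquad\|q(X)\|\ge c,\qquad\|X\|\le C_n\eps^{-1/(n-2s)}.$$
Theorem \ref{main} follows on letting $n$ tend to infinity sufficiently slowly as $\eps\to0$.
\end{proof}

The construction also identifies the Banach spaces on which the consistency criterion holds.

\begin{proposition}
Let $Z$ be a non-zero complex Banach space. Every consistent system can be solved to within $\eps$ by operators on $Z$ of norm at most $\eps^{-o(1)}$ if and only if $Z\cong Z\oplus Z$.
\end{proposition}

\begin{proof}
The relations $y_ix_j=\delta_{ij}$ $(i,j=1,2)$ and $x_1y_1+x_2y_2=1$ are consistent. A good approximate solution gives maps $Z\oplus Z\to Z$ and $Z\to Z\oplus Z$ whose products in both orders are invertible. This proves necessity.

For sufficiency, take $J=I\cap F_{2n}$ with $n>2s$. Apart from the numerical bounds, the proof of (a) in Proposition \ref{core} needs only an isomorphism $K\cong K_0\oplus(A_n\otimes K)$, with $W$ set equal to zero on $A_n\otimes K_0$, and a sufficiently small $z>0$. We may thus take $K=K_0=Z$. Then $W$ and $P_nW$ are linear maps on the finite dimensional space $A_n\otimes(\C\oplus A_n)$, tensored with the identity of $Z$. Hence $M=G_0\oplus\dots\oplus G_{n+1}$, where each $G_l$ is a finite (possibly zero) power of $Z$, $G_0\neq0$, and $M_l=G_0\oplus\dots\oplus G_l$ for $l\le n$. In particular $M\cong Z$.

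Let $S$ act as $t^{-l}$ on $G_l$, where $0<t\le1$, and put $X_i\coloneqq SY_iS^{-1}$. Each $Y_i$ raises the index $l$ by at most one, while $p_j(Y)$ vanishes on $M_{n-s}$ and takes values in $M_s$. Therefore $\|X\|\le C_{n,Z}/t$ and $\|p(X)\|\le C_{n,Z}t^{n-2s}$. We conclude as before.
\end{proof}

\section{Proof of the logarithmic bounds}

Let $p$ be as in Theorem \ref{lie}. Put $\nu=2$ if all the $\ell_{ij}$ are constants, and $\nu=1$ otherwise.

\begin{lemma}[Sorting]\label{sort}
For $J=I\cap F_{2n}$ there are a normal basis and weights $\rho_i=O(n^{1/\nu})$ for which \eqref{kappa} holds with $\kappa=2$.
\end{lemma}

\begin{proof}
All identities below are in $F/I$. Call the words $x^\alpha=x_1^{\alpha_1}\cdots x_d^{\alpha_d}$, $\alpha\in\N^d$, \emph{sorted}. The sorted words of length at most $l$ span $A_l$. Order $\N^d$ first by total degree $|\alpha|$ and then lexicographically. Call $\alpha$ \emph{reducible} if $x^\alpha$ is a linear combination of the $x^\gamma$ with $\gamma<\alpha$. The $x^\alpha$ with $\alpha$ not reducible and $|\alpha|\le2n$ form a normal basis.

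By Dickson's lemma there is a finite set $\mathcal B$ of reducible exponents such that every reducible exponent lies in $\mathcal B+\N^d$. For each $\beta\in\mathcal B$ fix an identity
\begin{equation}\label{red}
x^\beta=\sum_{\gamma<\beta}c_{\beta\gamma}x^\gamma.
\end{equation}
Let $b\ge2$ be an integer exceeding $|\beta|$ for all $\beta\in\mathcal B$, and put $\rho_i\coloneqq\lambda\Lambda^{b^{d-i}}$. By the \emph{weight} of an expression $\sum c_ww$ we mean $\sum|c_w|\rho(w)$.

If $\gamma<\beta\in\mathcal B$ and $|\gamma|=|\beta|$, then comparing expansions in base $b$ gives $\rho(x^\gamma)\le\Lambda^{-1}\rho(x^\beta)$ for $\Lambda\ge1$. The terms of lower degree gain a factor $\lambda^{-1}$. So we can fix $\Lambda$ such that, for all large $\lambda$, the right side of \eqref{red} has weight at most $\frac12\rho(x^\beta)$. Fix $\eta>0$ with $(1+\eta)^b\le\frac54$. The weight of $\ell_{ij}$ is $O(\lambda^{-\nu}\rho_i\rho_j)$. Taking $\lambda=Cn^{1/\nu}$ with $C$ large, we make it at most $\frac{\eta}{4n}\rho_i\rho_j$.

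Call a word \emph{almost sorted} if it becomes sorted after deleting at most one letter. We claim that an almost sorted word $w$ with $|w|\le2n$ equals its sorted rearrangement plus a combination of shorter sorted words of weight at most $\eta\rho(w)$. Indeed, moving the exceptional letter into place takes at most $2n$ transpositions. Each produces an extra term $w'\ell_{ij}w''$ with $w'w''$ sorted. This term is a combination of shorter almost sorted words, of weight at most $\frac\eta{4n}\rho(w)$. By induction on length, sorting those words at most doubles the weight, and the claim follows.

Apply the claim once for each letter of $x^\gamma$. If $|\gamma|\le b$ and $|\gamma+\alpha|\le2n$, we find that $x^\gamma x^\alpha-x^{\gamma+\alpha}$ is a combination of sorted words of length less than $|\gamma+\alpha|$, of weight at most $\frac14\rho(x^{\gamma+\alpha})$. Now multiply \eqref{red} on the right by $x^\alpha$, where $|\beta+\alpha|\le2n$. This expresses $x^{\beta+\alpha}$ in terms of sorted words with smaller exponents, with weight at most
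$$\big(\tfrac12\cdot\tfrac54+\tfrac14\big)\rho(x^{\beta+\alpha})\le\rho(x^{\beta+\alpha}).$$
By induction along the ordering, $\|x^\alpha\|\le\rho(x^\alpha)$ whenever $|\alpha|\le2n$. One more application of the claim gives $\|x_ix^\alpha\|\le2\rho_i\rho(x^\alpha)$ for $|\alpha|<2n$, which implies \eqref{kappa}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lie}]
Lemma \ref{sort} and Corollary \ref{hilbert}, with $q=1$ and $t=\frac12$, give $X\in B(H)^d$ with
$$\|X\|=O(n^{1/\nu}),\qquad\|p(X)\|=O(n^s2^{-n}).$$
The upper bounds follow on taking $n=\lceil C\log\frac1\eps\rceil$ with $C$ large.

For $\nu=2$, sharpness is Popa's bound in Theorem \ref{old}. For $\nu=1$, consider the relations
$$[h,e]=e,\qquad[h,f]=-f,\qquad ef=(h-\tfrac12)^2,\qquad fe=(h+\tfrac12)^2.$$
They imply $[e,f]=-2h$. They are consistent: on the space with basis $(v_j)_{j\in\mathbb Z}$, take $hv_j=jv_j$, $ev_j=(j+\frac12)v_{j+1}$ and $fv_j=(j-\frac12)v_{j-1}$.

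Suppose that operators $h,e,f$ of norm at most $R$ satisfy these relations to within $\eps$, and put $m\coloneqq\lceil2R+1\rceil$. By the symmetry $(h,e,f)\mapsto(-h,f,e)$, we may assume that the spectrum of $h$ contains a point with non-negative real part. The Leibniz rule gives
\begin{equation}\label{leib}
\|he^j-e^j(h+j)\|\le m^j\eps\qquad(0\le j\le m).
\end{equation}
For $j=m$ this yields $(m-2R)\|e^m\|\le m^m\eps$, so $\|f^me^m\|\le m^{2m}\eps$. For $j<m$ we have $\|h+\frac12\|\le m$ and $\|h+j+\frac12\|\le2m$. Using the relation for $fe$ once and \eqref{leib} twice, we get
$$\|f^{j+1}e^{j+1}-f^je^j(h+j+\tfrac12)^2\|\le4m^{2j+1}\eps.$$
By telescoping, $G\coloneqq\prod_{j=0}^{m-1}(h+j+\frac12)^2$ differs from $f^me^m$ by at most $4^mm^{2m}\eps$. Hence $\|G\|\le2\cdot4^mm^{2m}\eps$. On the other hand, the spectral mapping theorem gives
$$\|G\|\ge\prod_{j=0}^{m-1}(j+\tfrac12)^2\ge(m!/2^m)^2\ge(m/6)^{2m}.$$
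Thus $2\cdot144^m\eps\ge1$, and so $R\ge c\log\frac1\eps$ for small $\eps$.
\end{proof}

\section{Proof of the universal bound}

We have no useful bound on $\kappa$ for $I\cap F_{2n}$, since a relation of low degree may have only derivations of enormous degree. We use instead the smallest truncated ideal containing the $p_j$.

\begin{lemma}[Height bound]\label{height}
Let $p$ be consistent, with algebraic coefficients. For all large $n$ there are a truncated ideal $J\subset F_{2n}$ containing the $p_j$, and a normal basis, for which \eqref{kappa} holds with $\rho_i=1$ and $\kappa\le\exp\exp\exp(Cn)$.
\end{lemma}

\begin{proof}
After scaling, the coefficients of the $p_j$ lie in the ring of integers $\mathcal O$ of a number field, say of degree $e$. The \emph{height} of a polynomial over $\mathcal O$ is the largest modulus of a conjugate of one of its coefficients. Put $Q\coloneqq\dim F_{2n}\le(d+1)^{2n}$, and order words first by length and then lexicographically.

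Suppose that a subspace $U\subset F_{2n}$ is spanned by polynomials over $\mathcal O$ of height at most $h$, where $h\ge Q$. Let $\mathcal L$ be the set of leading words of non-zero elements of $U$. For $w\in\mathcal L$ there is a unique $f_w\in U$ whose coefficient is $1$ at $w$ and $0$ at all other words of $\mathcal L$. Its leading word is $w$, and the $f_w$ with $|w|\le l$ form a basis of $U\cap F_l$. By Cramer's rule there is a non-zero $\Delta\in\mathcal O$ such that $\Delta$ and all the $\Delta f_w$ are defined over $\mathcal O$ and have height at most $Q!\,h^Q\le h^{2Q}$.

Let $J_0$ be the span of the $p_j$, and put
$$J_{r+1}\coloneqq J_r+\sum_i x_i(J_r\cap F_{2n-1})+\sum_i(J_r\cap F_{2n-1})x_i.$$
This sequence is stationary from $r=Q$ onwards and stays inside $I$. Hence $J\coloneqq J_Q$ is a truncated ideal. By the previous paragraph, $J_r$ is spanned by polynomials over $\mathcal O$ of height at most $h_r\coloneqq(CQ)^{(2Q)^r}$.

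Now take $U=J$. The words of length at most $2n$ outside $\mathcal L$ form a normal basis. The product of the conjugates of $\Delta$ is a non-zero integer, so $|\Delta|\ge h_{Q+1}^{1-e}$. Thus all coefficients of the $f_w$ have modulus at most $h_{Q+1}^e$, and every word of length at most $2n$ has norm at most $Qh_{Q+1}^e$ in $A_{2n}$. We may take this number as $\kappa$. Since $\log\log\kappa=O(Q\log Q)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{universal}(i)]
Write $L\coloneqq\log\frac1\eps$ and take $n=\lfloor c\log\log L\rfloor$. If $c$ is a small constant and $L$ is large, then Lemma \ref{height} gives $\log\kappa\le\sqrt L$. Apply Corollary \ref{hilbert} with $q=1$, and with $t$ chosen so that $CR^st^{n-2s}=\eps$. We obtain $\|p(X)\|\le\eps$ and
$$\|X\|\le\exp\Big(O(\sqrt L)+\frac{L+O(\sqrt L)}{n-2s}\Big)=\exp\Big(O\Big(\frac L{\log\log L}\Big)\Big).\qedhere$$
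\end{proof}

For the lower bound we build a system in which a word of length $O(\log j)$ equals the scalar $\lambda_j\coloneqq2^{2^j}$, and in which this can be derived using only words of length $O(\log j)$. There are eleven unknowns,
$$a,b_0,b_1,v,\qquad a',b_0',b_1',v',\qquad u_1,u_2,u_3.$$
We require that $av=2$, that each unknown in the first group commutes with each unknown in the second, and that for $i=0,1$,
\begin{equation}\label{machine}
\begin{aligned}
u_1b_0&=b_1,&\qquad u_1b_1&=b_0u_1,&\qquad u_1v&=b_1v,\\
u_2b_i&=b_ib_i'u_2,& u_2v&=vv',& aa'u_2&=au_1,\\
u_3b_i&=b_i'u_3,& u_3v&=v',& a'u_3&=a.
\end{aligned}
\end{equation}
We read a word $\beta$ in $b_0,b_1$ as a binary numeral $[\beta]$, least significant digit first. Thus $[\emptyset]=0$ and $[b_i\beta]=i+2[\beta]$. Let $\beta'$ be the primed copy of $\beta$. Define $\beta^+$ by
$$\emptyset^+=b_1,\qquad(b_0\beta)^+=b_1\beta,\qquad(b_1\beta)^+=b_0\beta^+,$$
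so that $[\beta^+]=[\beta]+1$. The unknowns $u_1,u_2,u_3$ respectively increment, duplicate and relabel a numeral.

\begin{proof}[Proof of Theorem \ref{universal}(ii)]
We first check that this system is consistent. Let $Z$ be the vector space whose basis consists of the infinite strings in $b_0,b_1,v$ that are eventually equal to $v$. The letters $b_0,b_1,v$ act on $Z$ by prefixing. Every basis string is uniquely of the form $\beta v\zeta$, with $\beta$ a word in $b_0,b_1$ and $\zeta$ a basis string. Put $a(\beta v\zeta)\coloneqq\lambda_{[\beta]}\zeta$.

On $Z\otimes Z$, let the unprimed letters act on the first factor, and let the primed letters act in the same way on the second. Every basis vector of $Z\otimes Z$ is again uniquely of the form $\beta v\zeta$, now with $\zeta$ a basis vector of $Z\otimes Z$. Put
$$u_1(\beta v\zeta)\coloneqq\beta^+v\zeta,\qquad u_2(\beta v\zeta)\coloneqq\beta v\beta'v'\zeta,\qquad u_3(\beta v\zeta)\coloneqq\beta'v'\zeta.$$
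The relation $aa'u_2=au_1$ holds because $\lambda_j^2=\lambda_{j+1}$. The other relations are immediate from the definitions.

Now let $\beta_0=\emptyset$, $\beta_{j+1}=\beta_j^+$ and $y_j\coloneqq a\beta_jv$. The relations give
\begin{equation}\label{square}
y_{j+1}=au_1\beta_jv=aa'u_2\beta_jv=(a\beta_jv)(a'\beta_j'v')=y_j\,a'u_3\beta_jv=y_j^2.
\end{equation}
If $\beta_j$ and $\beta_{j+1}$ have length at most $l$, this derivation has $O(l^2)$ steps. Each step applies one relation inside a word of length $O(l)$.

Suppose that operators of norm at most $R$ satisfy the system to within $\eps$, where $R$ is large. Put $m\coloneqq\lceil2\log_2\log R\rceil$. The words $\beta_0,\dots,\beta_m$ have length at most $l\coloneqq1+\log_2m=O(\log\log\log R)$. Following the derivation \eqref{square} with these operators, we get
$$\|y_{j+1}-y_j^2\|\le\eta\coloneqq R^{Cl}\eps\qquad(0\le j<m).$$
The relative errors $\delta_j\coloneqq\|\lambda_j^{-1}y_j-1\|$ therefore satisfy $\delta_0\le\eta$ and
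$$\delta_{j+1}\le2\delta_j+\delta_j^2+\eta.$$
If $4^m\eta\le\frac12$, then by induction $\delta_j\le4^j\eta\le\frac12$ for all $j\le m$. This would give
$$R^{l+2}\ge\|y_m\|\ge\tfrac12\lambda_m\ge\tfrac12\,2^{\log^2R},$$
which is false for large $R$. Hence $4^m\eta>\frac12$, and so
$$\eps>R^{-C_1\log\log\log R}$$
for some constant $C_1\ge1$. When $\eps$ is small, this inequality fails for $R=\eps^{-1/(C_1\log\log\log\frac1\eps)}$. So $R_p(\eps)$ is at least this large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{universal}(iii)]
For $\alpha$ on the unit circle, let $p^\alpha$ be the system
$$uv=\alpha vu,\qquad ue=\alpha e,\qquad v'v=1,\qquad e'e=1,\qquad u'(u-1)=1$$
in six unknowns. If $\alpha^j=1$ for some $j\ge1$, then the left invertible element $(u-1)v^{j-1}e$ vanishes, so $p^\alpha$ is inconsistent. Otherwise $p^\alpha$ is consistent. To see this, take $Z=\bigoplus_{j\ge1}Z_j$, with each $Z_j$ of countably infinite dimension. Let $u$ act as $\alpha^j$ on $Z_j$, let $v$ map each $Z_j$ bijectively onto $Z_{j+1}$, and let $e$ map $Z$ bijectively onto $Z_1$. Then $v$, $e$ and $u-1$ are injective, so they have linear left inverses.

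Let $\zeta$ be a root of unity and let $m\ge1$. By Proposition \ref{easy} there is $\eps<1/m$ such that $R_{p^\zeta}(2\eps)>R\coloneqq\eps^{-\delta(\eps)}$. If $|\alpha-\zeta|<\eps/R^2$, then the values of $p^\alpha$ and $p^\zeta$ differ by at most $\eps$ on tuples of norm at most $R$, so $R_{p^\alpha}(\eps)\ge R$. Hence, for each $m$, the set of $\alpha$ such that $R_{p^\alpha}(\eps)\ge\eps^{-\delta(\eps)}$ for some $\eps<1/m$ contains a dense open subset of the circle. By Baire's theorem, some $\alpha$ which is not a root of unity belongs to all of these sets.
\end{proof}

\section{Open questions}

Theorem \ref{universal} determines the worst growth of $R_p$ over all systems with algebraic coefficients, and Theorem \ref{lie} does the same within two smaller classes. We do not know an algebraic invariant that gives the order of $R_p$ for each individual system. For example, is $R_f(\eps)$ bounded by a power of $\log\frac1\eps$ for every single non-constant polynomial $f$?

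Brown and Pearcy \cite{bp} proved that, on a separable Hilbert space, every operator that is not a compact perturbation of a scalar is a commutator. Theorem \ref{exact} shows that each non-constant $f$ takes some value $\lambda+Q$ with $Q^2=0$, for every $\lambda\in\C$, but it does not let us prescribe $Q$. Is $T\otimes1\in B(H\otimes H)$ a value of $f$ for every non-scalar $T\in B(H)$?

Finally, our construction needs a space that contains many copies of itself. For matrices, the trace gives further obstructions, as in the case of $[D,X]=1$. So does the fact that one-sided inverses are two-sided. It would be interesting to describe the systems that can be solved to within $\eps$ by matrices of unrestricted size and of norm $\eps^{-o(1)}$.

\begin{thebibliography}{99}

\bibitem{bp} A.~Brown and C.~Pearcy, \emph{Structure of commutators of operators}, Ann. of Math. (2) \textbf{82} (1965), 112--127.

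\bibitem{cei} M.~Clegg, J.~Edmonds and R.~Impagliazzo, \emph{Using the Groebner basis algorithm to find proofs of unsatisfiability}, Proc. 28th ACM Symposium on Theory of Computing (1996), 174--183.

\bibitem{hm} J.~W.~Helton and S.~McCullough, \emph{A Positivstellensatz for non-commutative polynomials}, Trans. Amer. Math. Soc. \textbf{356} (2004), 3721--3737.

\bibitem{kvv} I.~Klep, V.~Vinnikov and J.~Vol\v{c}i\v{c}, \emph{Null- and Positivstellens\"atze for rationally resolvable ideals}, Linear Algebra Appl. \textbf{527} (2017), 260--293.

\bibitem{ml} L.~Makar-Limanov, \emph{Algebraically closed skew fields}, J. Algebra \textbf{93} (1985), 117--135.

\bibitem{mm} E.~W.~Mayr and A.~R.~Meyer, \emph{The complexity of the word problems for commutative semigroups and polynomial ideals}, Adv. Math. \textbf{46} (1982), 305--329.

\bibitem{popa} S.~Popa, \emph{On commutators in properly infinite $W^*$-algebras}, in: Invariant Subspaces and Other Topics, Oper. Theory Adv. Appl. \textbf{6}, Birkh\"auser, 1982, 195--207.

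\bibitem{rota} G.-C.~Rota, \emph{On models for linear operators}, Comm. Pure Appl. Math. \textbf{13} (1960), 469--472.

\bibitem{sss} G.~Salomon, O.~M.~Shalit and E.~Shamovich, \emph{Algebras of bounded noncommutative analytic functions on subvarieties of the noncommutative unit ball}, Trans. Amer. Math. Soc. \textbf{370} (2018), 8639--8690.

\bibitem{tao} T.~Tao, \emph{Commutators close to the identity}, J. Operator Theory \textbf{82} (2019), 369--382.

\bibitem{volcic} J.~Vol\v{c}i\v{c}, \emph{Dimension-free matricial Nullstellens\"atze for noncommutative polynomials}, arXiv:2403.06270.

\bibitem{wielandt} H.~Wielandt, \emph{\"Uber die Unbeschr\"anktheit der Operatoren der Quantenmechanik}, Math. Ann. \textbf{121} (1949), 21.

\bibitem{wintner} A.~Wintner, \emph{The unboundedness of quantum-mechanical matrices}, Phys. Rev. \textbf{71} (1947), 738--739.

\bibitem{yy} S.~Yan and J.~Yang, \emph{On a rank Nullstellensatz conjecture for noncommutative polynomials}, arXiv:2610.01804.

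\end{thebibliography}

\end{document}
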